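\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\newcounter{pt}[section]
\renewcommand{\thept}{\thesection.\arabic{pt}}
\newcommand{\point}{\medbreak\noindent\refstepcounter{pt}\textbf{\thept.} }
\newcommand{\g}{\mathfrak g}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fii}{\mathfrak i}
\newcommand{\fn}{\mathfrak n}
\newcommand{\ft}{\mathfrak t}
\newcommand{\fz}{\mathfrak z}
\newcommand{\fZ}{\mathfrak Z}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cT}{\mathcal T}
\newcommand{\cU}{\mathcal U}
\newcommand{\Ga}{\mathbb G_a}
\newcommand{\oX}{\overline X}
\newcommand{\oM}{\overline M}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\Der}{Der}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\ad}{ad}
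\DeclareMathOperator{\tr}{tr}

\title{A Duflo isomorphism for the differential operators\\ commuting with an arbitrary algebraic group action}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent Let a connected linear algebraic group $G$ act on a smooth variety $X$ in characteristic zero. We prove that two algebras are isomorphic: the invariant functions on $T^*X$ which are algebraic over the moment map, and the invariant differential operators on half-densities which are algebraic over $U(\g)$. This contains the isomorphisms of Duflo (for $X=G$) and of Knop (for reductive $G$). Nothing is assumed about the group or the stabilizers, and no invariant connection is required. For every multiplicity free action it follows that the whole algebra of invariant operators is isomorphic to the whole algebra of invariant symbols.

The proof combines Fourier transforms along abelian normal subgroups, a proper model of the moment map, and an Artin--Schreier identity in large characteristic.
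\end{abstract}

\section{Introduction and the statement of the main theorem}

Suppose that a Lie algebra $\g$ has been represented by differential operators. Which operators commute with it, and is the algebra they form determined by its classical limit? Durov, Meljanac, Samsarov and \v Skoda \cite{DMSS} give a universal representation of $\g$ in a completed Weyl algebra, and propose the computation of its commutant. Their representation is the action of a group on itself, written in exponential coordinates. On the group the commutant is a second copy of $U(\g)$. The two copies meet in the centre, which by Duflo's theorem \cite{Duflo1} is isomorphic to $S(\g)^\g$. We show that such an isomorphism exists for every representation coming from an algebraic group action.

Let $k$ be a field of characteristic zero, $G$ a connected linear algebraic group over $k$, and $X$ a smooth geometrically irreducible $G$-variety. Denote by $\cD(X)$ the algebra of differential operators on half-densities; for $X=\mathbb A^n$ it is the Weyl algebra. The action gives homomorphisms
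\[
\mu:S(\g)\to\cO(T^*X),\qquad \hat\mu:U(\g)\to\cD(X).
\]
Define
\begin{align*}
\fz(X)&=\{a\in\cO(T^*X)^G\mid a\text{ is algebraic over }\mu(S(\g))\},\\
\fZ(X)&=\{v\in\cD(X)^G\mid \textstyle\sum_j x_jv^j=0\text{ for some }x_j\in\hat\mu(U(\g)),\text{ not all zero}\}.
\end{align*}
The graded algebra $\fz(X)$ consists of the invariants which are locally constant on the generic fibres of the moment map. For $X=G$ the two sets are $S(\g)^G$ and the centre of $U(\g)$.

\medskip\noindent
{\bf Main theorem.} {\it The set $\fZ(X)$ is a subalgebra of the centre of $\cD(X)^G$, and there is an isomorphism of algebras
\[
Q:\fz(X)\stackrel\sim\longrightarrow\fZ(X)
\]
such that $Q(a)$ has principal symbol $a$ for every homogeneous $a$.}

\medskip
The action is called {\it multiplicity free} if the generic $G$-orbits in $T^*X$ are coisotropic.

\medskip\noindent
{\bf Corollary A.} {\it If the action is multiplicity free, then $\cD(X)^G\cong\cO(T^*X)^G$ as algebras, and every homogeneous invariant symbol is the symbol of an invariant operator.}

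\medskip\noindent
{\bf Corollary B.} {\it Suppose that the transcendence degree of $\gr\cD(X)^G$ equals the codimension of a generic orbit in $T^*X$. Then the centre of $\cD(X)^G$ is isomorphic to the Poisson centre of $\cO(T^*X)^G$.}

\medskip
For $X=G/H$ these are statements about the algebras
\[
\Big(U(\g)\big/U(\g)\{y-\tfrac12\tr_{\g/\mathfrak h}\ad y\mid y\in\mathfrak h\}\Big)^H
\quad\text{and}\quad S(\g/\mathfrak h)^H .
\]
Duflo \cite{Duflo2} conjectured that their centres are isomorphic. The main theorem identifies the parts of these centres which are governed by $\g$, for every algebraic $H$. The basic obstacle is noted in the introduction of \cite{CT}: when $\mathfrak h$ has no invariant complement, there is no natural linear map from symbols to invariant operators. Thus the existence of the operators $Q(a)$ is itself a part of the theorem.

Sections~\ref{s:pre} and~\ref{s:complete} collect the tools. In Section~\ref{s:bir} the theorem is reduced to a birational statement. The point is that an identity modulo large primes prevents $Q(a)$ from having poles. Section~\ref{s:heis} proves the birational statement for reductive groups extended by a Heisenberg group, and Section~\ref{s:end} reduces all groups to these.

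The closest earlier result is the theorem of {\sc F.~Knop} \cite{Knop2}, which treats reductive $G$ (for operators on functions). We borrow from \cite{Knop1,Knop2} the complete models of Section~\ref{s:complete} and the description of the little Weyl group by the moment map, but we do not use his theorem. {\sc I.~Losev} \cite{Losev} has an analogue for affine Hamiltonian varieties of reductive groups. Work on non-reductive groups concerns special homogeneous spaces: symmetric \cite{Torossian,CT}, nilpotent \cite{CG,FLMM}, and certain Riemannian ones \cite{Rybnikov}. Induction on abelian ideals is the classical device of the orbit method, used in \cite{Duflo1,Torossian}. The Artin--Schreier identity for the centre of a reductive enveloping algebra goes back to \cite{Veldkamp,MR}. Lemma~\ref{p:torsion} is a case of the cohomological flatness studied in \cite{Raynaud}. The idea of passing from operators to symbols through large primes appears, for example, in \cite{BKK}.

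{\it Notation.} We write $\sigma$ for the principal symbol, and $k(\mu)$ for the fraction field of $\mu(S(\g))$. Absolute values are non-archimedean and multiplicative. A vector space is called rational if it comes with a $\mathbb Q$-form.

\section{Prerequisites on half-densities, reductions and derivations}\label{s:pre}

\point\label{p:half} (Half-densities) Let $K$ be the function field of a variety over $k$. The algebra $\cD(K)$ is generated by $K$ and the Lie derivatives $L_\xi$, which are additive in $\xi\in\Der_kK$ and satisfy
\begin{equation}\label{eq:lie}
[L_\xi,f]=\xi f,\qquad [L_\xi,L_\eta]=L_{[\xi,\eta]},\qquad L_{f\xi}=\tfrac12(fL_\xi+L_\xi f).
\end{equation}
A choice of coordinates identifies it with $K[\partial_1,\dots,\partial_n]$. It is an Ore domain, and its associated graded algebra is the Poisson algebra $\cO(K)=S_K(\Der_kK)$. Order and symbol extend to the skew field of fractions. We call $|v|=2^{\deg v}$ the {\it degree absolute value}, on both $\Frac\cD(K)$ and $\Frac\cO(K)$.

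If $k\subset F\subset K$, the algebra formed over the ground field $F$ is the centralizer of $F$ in $\cD(K)$. The same holds for $\cO(K)$ and the Poisson centralizer. Both facts are seen in coordinates adapted to $F$.

\point (Reductions) Any finite collection of our objects is defined over a finitely generated subring $k_0\subset k$. A {\it reduction} is the base change along a homomorphism from $k_0$ to an algebraically closed field of characteristic $p>0$. Reduced objects keep their names. A property holds for {\it almost all} reductions if it holds for all of them once $k_0$ is suitably enlarged; arbitrarily large $p$ then still occur. We use the usual spreading out without comment. In particular, almost all reductions preserve smoothness, geometric irreducibility, dimensions of supports, coherent cohomology under a projective morphism, and the orders of finitely many given functions along a given divisor.

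\point (The $p$-centre) In characteristic $p>2$ the relations \eqref{eq:lie} define the crystalline differential operators. There is an injective ring homomorphism from $\cO(K)$ to the centre of $\cD(K)$,
\[
\phi(f)=f^p,\qquad \phi(\xi)=L_\xi^p-L_{\xi^{[p]}},
\]
and $\sigma(\phi(a))=\sigma(a)^p$; see \cite{BMR}. (Half-densities give the same algebra as the $(p+1)/2$-th power of the canonical bundle.) On a coordinate field, $\phi$ has the value $\partial_i^p$. Hence $\phi$ is compatible with the change of ground field in \ref{p:half}. We also write $\phi$ for the homomorphism $S(\g)\to U(\g)$, $x\mapsto x^p-x^{[p]}$. For an algebraic action, $\hat\mu\phi=\phi\mu$.

\point\label{p:tame} {\bf Lemma.} {\it Let $\Delta$ be a skew field with a discrete absolute value, trivial on $\mathbb Q$, such that $|xy-yx|<|xy|$ for $x,y\ne0$. Let $L\subset L'\subset\Delta$ be commutative fields with $[L':L]$ finite, and $\partial:L'\to\Delta$ a derivation. If $|\partial x|\le c|x|$ on $L$, where $c\geq0$, then the same holds on $L'$.}

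{\it Proof.} The valuation ring of $L'$ is a localization of a finite algebra over that of $L$. So the ratio $|\partial x|/|x|$ is bounded on $L'$, and it attains its maximum $c'$ at some $x$. Suppose that $c'>c$. Replacing $x$ by $x^e/y$ with suitable $e\geq1$ and $y\in L$ does not change the ratio, so we may assume $|x|=1$. Lift the minimal polynomial of the residue of $x$ to a polynomial $P$ over the valuation ring of $L$. The residue characteristic is zero, so $|P(x)|<1=|P'(x)|$. Now $\partial(P(x))$ equals $P'(x)\partial x$ up to terms smaller than $c'$. Thus $|\partial(P(x))|=c'>c'|P(x)|$, a contradiction. Q.E.D.

\section{Complete models}\label{s:complete}

\point\label{p:model} Choose a smooth projective $G$-variety $\oX$, equivariantly birational to $X$, on which the sheaf $\cT$ of vector fields generated by $\g$ is locally free. To obtain it, complete an invariant open subset of $X$, take the closure of the graph of the rational map $x\mapsto\g_x$ to a Grassmannian, and resolve equivariantly. Put
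\[
\oM=\Spec_{\oX}S\cT\subset\oX\times\g^*,\qquad A=H^0(\oM,\cO).
\]
The variety $\oM$ is smooth, and projective over $\g^*$. Hence $A$ is a normal domain, finite over $S(\g)$, and $\Frac A$ is algebraically closed in $k(\oM)$.

Let $\cU$ be the sheaf of operators on half-densities generated by $\cO_{\oX}$ and $\hat\mu(\g)$. By \eqref{eq:lie} it contains $L_\xi$ for all sections $\xi$ of $\cT$, so $\gr\cU=S\cT$. The algebra $\cA=H^0(\oX,\cU)$ therefore satisfies
\[
\hat\mu(U(\g))\subset\cA,\qquad \gr\cA\subset A .
\]

\point\label{p:central} {\bf Proposition.} {\it $\fZ(X)$ is a central subalgebra of $\cD(X)^G$, and $\gr\fZ(X)\subset\fz(X)$.}

{\it Proof.} Let $E$ be the skew field of fractions of $\hat\mu(U(\g))$, and $C$ its centre. An element $v\in\fZ(X)$ commutes with $E$. So the polynomials over $E$ which vanish at $v$ form a nonzero two-sided ideal, and its monic generator has coefficients in $C$. For $u\in\cD(X)^G$, the derivation $\ad u$ of the field $C(v)$ into $\Frac\cD(k(X))$ vanishes on $C$. By Lemma~\ref{p:tame}, for the degree absolute value and $c=0$, it vanishes on $v$. Hence the elements of $\fZ(X)$ are central and algebraic over $C$, so they form an algebra. The symbols of elements of $C$ lie in $\Frac A$. The top terms of an equation for $v$ show that $\sigma(v)$ is algebraic over $\Frac A$, hence over $k(\mu)$. Q.E.D.

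\point\label{p:torsion} {\bf Lemma.} {\it The torsion submodule of the $A$-module $H^1(\oM,\cO)$ is supported in codimension at least two.}

{\it Proof.} Let $R$ be the local ring of $A$ at a prime of height one, $\pi$ a uniformizer, and $Y=\oM\otimes_AR$. The generic fibre of $Y$ is geometrically integral. Let $e$ be a common multiple of the multiplicities of the components of the special fibre, and let $Y'$ be the normalization of $Y\otimes_RR[\pi^{1/e}]$. By Abhyankar's lemma the special fibre of $Y'$ is reduced, and it is geometrically connected. Its functions are therefore constant and lift to $Y'$. This means that $H^1(Y',\cO)$ has no torsion. The trace exhibits $H^1(Y,\cO)$ as a direct summand of it. Q.E.D.

\point\label{p:normal} {\bf Proposition.} {\it For almost all reductions, with $\cA$ formed on the reduced variety, the following hold.

(a) The skew field $\Frac\cA$ is generated by $\hat\mu(\g)$ and $\phi(A)$.

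(b) If $v$ lies in the centre of $\Frac\cA$ and is integral over the centre of $\cA$, then $v\in\cA$.}

{\it Proof.} The ring $\phi(A)$ is central in $\cA$. Thus $\gr\cA$ lies between $A_0=A^p\cdot\mu(S(\g))$ and $A$, and $\cA$ is a finite $\phi(A)$-module. For large $p$ the extension $\Frac A/k(\mu)$ is separable, hence generated by $p$-th powers. So $A/A_0$ is a torsion $A^p$-module. Comparing ranks over $\phi(A)$ gives (a).

The spectral sequence of the filtered sheaf $\cU$ consists of $A_0$-modules. It filters $A/\gr\cA$ with quotients the images of the successive differentials leaving $H^0$. These images are also the successive quotients of an increasing chain of submodules of $H^1(\oM,\cO)$, starting from zero. Since $A/\gr\cA$ is torsion, the chain lies in the torsion submodule. By Lemma~\ref{p:torsion}, which persists under almost all reductions, $A/\gr\cA$ is supported in codimension at least two.

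Let $v$ be as in (b). Then $\cA[v]$ is finite over $\phi(A)$, so $c\cA[v]\subset\cA$ for some nonzero $c\in\phi(A)$. The ring $\gr\cA[v]$ lies in $\sigma(c)^{-1}A$, hence in $A$ by normality. Therefore $\cA[v]/\cA$ is supported in codimension at least two. So the symbols of the ideal
\[
J=\{c\in\phi(A)\mid cv\in\cA\}
\]
have a common zero set of codimension at least two in $\Spec A$.

Suppose that $v\notin\cA$. Cover $\oX$ by finitely many affine open sets $X_\alpha$, and write $v=u_\alpha+b_\alpha$ with $u_\alpha\in\cU(X_\alpha)$ and $b_\alpha$ of least possible order. Let $m$ be the largest order of a nonzero $b_\alpha$. The symbols of the $b_\alpha$ in degree $m$ have regular differences, and by minimality they are not all regular. They define a nonzero section $s$ of $k(\oM)/\cO_{\oM}$, killed by the symbols of $J$. Its polar divisor $E\ne0$ thus has an image of dimension $d\le\dim A-2$ in $\Spec A$. Moreover $s$ induces a nonzero section of $\cO(E)$ on each component of $E$.

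This contradicts the negativity of exceptional curves. Indeed, cut $\oM$ by $d$ general hyperplanes from $\Spec A$ and by $\dim\oM-d-2$ general very ample divisors. Normalizing a component which meets $E$, we obtain a surface, generically finite over $\Spec A$. On it $E$ is a nonzero effective divisor contracted to points, so $E^2<0$. But the sections just found show that $E$ has nonnegative degree on each of its components. Q.E.D.

\section{Reduction to a birational statement}\label{s:bir}

\point (Systems) The induction will produce twisted actions, which we encode as follows. A {\it system} over $k$ consists of
\begin{itemize}
\item a connected linear algebraic group $G$, with an element $Z\in\g$ generating a central subgroup $\Ga$;
\item the trace form $q$ on $\g$ of some representation of $G$ with unipotent kernel;
\item a geometrically irreducible $G$-variety $X$, up to birational equivalence, on which $Z\neq0$.
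\end{itemize}
The form $q$ is positive definite on cocharacters and serves only to normalize a construction. Put
\[
\cD=\cD(k(X))^{\Ga}/(Z-1),\qquad \cO=\cO(k(X))^{\Ga}/(Z-1).
\]
Write $k(X)=K(s)$ with $K=k(X)^{\Ga}$ and $Z=\partial/\partial s$. Then $\cD=\cD(K)$ and $\cO=\cO(K)$, and $\g$ acts by operators of order at most one. As $\phi(Z)=Z^p$, the map $\phi$ descends to these quotients, independently of $s$. Let $\fz\subset\cO$ be the algebra of invariants which are algebraic over $k(\mu)$.

\point\label{p:datum} {\bf Definition.} A {\it Harish-Chandra datum} for a system is a subalgebra $\cP\subset\Frac\cO$, with $\Frac\cP$ algebraically closed in $\Frac\cO$, together with a homomorphism of $k$-algebras $Q:\cP\to\Frac\cD$, subject to the following conditions. There are a field $F\subset\cP$ finitely generated over $k$, a finite extension $F'/F$, a rational vector space $\fa^*$ and a finite group $W_M$ of its rational automorphisms, with
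\[
\cP\otimes_FF'=F'[\fa^*]^{W_M}.
\]
Moreover, $\fa^*$ has a rational basis, with corresponding $F'$-linear derivatives $\partial_i$, such that:

(i) there are nonzero $u_i$, algebraic over $\Frac\cO$, with $\{a,u_i\}=(\partial_ia)u_i$ for all $a\in\cP$;

(ii) for almost all reductions, $Q(\wp a)=\phi(a)$ for all $a\in\cP$.

\noindent Here $F'[\fa^*]$ is embedded over $\cP$ in an algebraic closure of $\Frac\cO$. The polynomial $\wp a$ is obtained from $a$ by raising the coefficients to the $p$-th power and substituting $\zeta_i^p-\zeta_i$ for each coordinate $\zeta_i$. This does not depend on the basis, for large $p$.

\point\label{p:birational} {\bf Theorem.} {\it Every system has a Harish-Chandra datum with $\fz\subset\cP$, such that $Q(\fz)$ lies in $\cD$ and consists of elements algebraic over $\hat\mu(U(\g))$. It can be chosen naturally with respect to isomorphisms of systems and extensions of the ground field.}

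Naturality implies that $Q(a)$ is $G$-invariant for $a\in\fz$. Indeed, a point of $G$ over any extension field gives an automorphism of the system which fixes $a$. The theorem is proved in Sections~\ref{s:heis} and~\ref{s:end}. The next two propositions hold for any datum.

\point\label{p:estimate} (The estimate) Let $R\subset K$ be the local ring of a prime divisor $\{t=0\}$ on a smooth model, and let $t,w_2,\dots,w_n$ be local coordinates. Normalize $|t|=1/2$. The {\it logarithmic absolute value} on $\cD$ is
\[
\Big|\sum f_\alpha\,(t\partial_t)^{\alpha_1}\partial_{w_2}^{\alpha_2}\cdots\partial_{w_n}^{\alpha_n}\Big|=\max|f_\alpha| .
\]
It is multiplicative, because conjugation by $t$ preserves it and the unit ball modulo $t$ is a domain. The same formula defines an absolute value on $\cO$.

{\bf Proposition.} {\it Let $a\in\cP$. Then $\sigma(Q(a))=\sigma(a)$, and $|Q(a)|\le|a|$ for every logarithmic absolute value.}

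{\it Proof.} Take either the degree absolute value, with $\epsilon=1/2$, or a logarithmic one, with $\epsilon=1$. In both cases $|\{b,b'\}|\le\epsilon|b||b'|$ on $\Frac\cO$. Also $|\phi(b)|=|b|^p$ after reduction. In the logarithmic case this holds because $\phi$ remains injective on the unit balls modulo their maximal ideals.

Put $L=\Frac\cP$ and $L'=F'(\fa^*)$, and take any extension of the absolute value from $L$ to $L'$. Since $L$ is algebraically closed in $\Frac\cO$, it extends compatibly to a finite extension of $\Frac\cO$ containing $L'$ and the $u_i$. For $b\in L$, Lemma~\ref{p:tame} applied to $\{b,\cdot\}$ gives
\[
|\partial_ib|=|\{b,u_i\}|/|u_i|\le\epsilon|b| .
\]
Applied to $\partial_i$, the lemma extends this inequality to $L'$. Hence
\begin{equation}\label{eq:der}
|\partial^\kappa a|\le\epsilon^{|\kappa|}|a|\quad\text{for all multi-indices }\kappa .
\end{equation}
Choose $C\geq1$ bounding the coordinate functions of $\fa^*$, for all extensions of the absolute value. This bound and \eqref{eq:der} amount to finitely many inequalities for the coefficients of minimal polynomials over $L$. They therefore persist under almost all reductions, as do the values $|a|$ and $|Q(a)|$.

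Pass to such a reduction, with $p$ larger than the degree $d$ of the polynomial $a$. Extend the absolute value to an algebraic closure $\Omega$ of the commutative field $\Frac Q(\cP)$. Extend $Q$ to a homomorphism $F'[\fa^*]\to\Omega$, that is, to a point $\zeta$ with $Q(b)=b(\zeta)$. Define $\xi$ by $\xi_i^p=\zeta_i^p-\zeta_i$. Condition (ii) says that $b(\xi)^p=\phi(b)$ for $b\in\cP$. So $b\mapsto b(\xi)$ is an isometric embedding of $L$, and our bounds apply to the values at $\xi$. In particular $|\xi_i|\le C$. Therefore $|\zeta_i|\le C$, and
\[
|\zeta_i-\xi_i|=|\zeta_i|^{1/p}\le C^{1/p}.
\]
Taylor's formula and \eqref{eq:der} now give
\[
|Q(a)-\phi(a)^{1/p}|=|a(\zeta)-a(\xi)|\le\epsilon\,C^{d/p}|a| .
\]
For $\epsilon=1$, letting $p\to\infty$ yields $|Q(a)|\le|a|$. For $\epsilon=1/2$ and large $p$, the operators $Q(a)^p$ and $\phi(a)$ have the same symbol. Thus $\sigma(Q(a))=\sigma(a)$ in these reductions, and hence in characteristic zero. Q.E.D.

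\point\label{p:regular} {\bf Proposition.} {\it Let $R$ be as in \ref{p:estimate}, and suppose that $\mu(\g)$ has coefficients in $R$. Let $a\in\fz\cap\cP$ have coefficients in $R$. If $Q(a)$ lies in $\cD$ and commutes with $\hat\mu(\g)$, then $Q(a)$ has coefficients in $R$.}

{\it Proof.} If some vector field from $\g$ is transversal to the divisor, the commutator with it raises the order of any pole. So an invariant operator has no pole. Assume now that $\g$ is tangent to the divisor. By \ref{p:estimate} it is enough to show that $|a|\le1$ for the logarithmic absolute value.

Write the completion of $R$ as $\kappa[[t]]$, with $\partial_t\kappa=0$. Let $\tau$ and $\eta$ be the symbols of $\partial_t$ and of the other coordinate fields. Fix an irrational $\theta\in(0,1)$ and give $t^i\tau^j$ the weight $i-\theta j$. Each nonzero $b\in\kappa[[t]][\tau,\eta]$ has a term $t^i\tau^jb_0$ of lowest weight, with $b_0\in\kappa[\eta]$. The bidegree $(i,j)$ is a valuation. If $b,b'$ have bidegrees $(i,j),(i',j')$ with $ij'\ne i'j$, then $\{b,b'\}$ has the nonzero lowest term
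\[
\pm(ij'-i'j)\,t^{i+i'-1}\tau^{j+j'-1}b_0b_0' .
\]
Suppose that $|a|>1$. For $\theta$ close to $1$, the bidegree of $a$ then satisfies $j>i\geq0$. A nonzero $b'\in\mu(S(\g))$ has $i'\geq j'\geq0$ by tangency. It commutes with $a$, so $ij'=i'j$, which forces $i'=j'=0$. Thus the valuation is trivial on $k(\mu)$ but not on the algebraic element $a$. This is impossible. Q.E.D.

\point (Theorem~\ref{p:birational} implies the main theorem) Apply it to $G\times\Ga$ acting on $X\times\Ga$, with any $q$. Then $\cD=\cD(k(X))$ and $\fz(X)\subset\fz$. For $a\in\fz(X)$ the operator $Q(a)$ is invariant and algebraic over $\hat\mu(U(\g))$. By \ref{p:regular} it has no pole along any divisor of $X$, so it lies in $\fZ(X)$. By \ref{p:estimate} the homomorphism $Q$ preserves symbols, so it is injective. By \ref{p:central} and induction on the order, it is surjective.

\section{Reductive groups extended by a Heisenberg group}\label{s:heis}

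In this section the unipotent radical of $G$ has Lie algebra $V\oplus kZ$, where the bracket on $V$ is a nondegenerate symplectic form times $Z$. The case $V=0$ is allowed. We prove Theorem~\ref{p:birational} with $\cP=\fz$ and $F=k$. Until \ref{p:transfer}, the field $k$ is algebraically closed.

\point (The centre) Let $L$ be a Levi subgroup preserving $V$, with maximal torus $T$ and Weyl group $W$. For $y\in\operatorname{Lie}L$ let $\tau_y\in S^2V$ be the element whose bracket acts on $V$ as $Z\ad y$. The map $y\mapsto y-\tau_y/Z$ embeds $\operatorname{Lie}L$ in $S(\g)[Z^{-1}]$, commuting with $V$. After symmetrizing $\tau_y$ it does the same in $U(\g)[Z^{-1}]$. Combined with the isomorphisms of Chevalley and Harish-Chandra, this gives canonical homomorphisms
\[
S(\ft)^W\to S(\g)[Z^{-1}]^G,\quad z\mapsto z^c,\qquad
S(\ft)^W\to U(\g)[Z^{-1}]^G,\quad z\mapsto z^q .
\]
For $z$ homogeneous of degree $d$, the element $Z^dz^q$ lies in $U(\g)$ and has symbol $Z^dz^c$.

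Choose a Borel subgroup of $L$ containing $T$, and a Lagrangian subspace $V_+\subset V$ stable under it. Let $\fn$ be the sum of its nilradical and $V_+$. Put $\fb=\ft\oplus kZ\oplus\fn$, with group $B$. If $y$ preserves $V_+$, then $\tau_y\in V\cdot V_+$. It follows that, with $Z$ inverted,
\begin{equation}\label{eq:hc}
z^c\equiv z \bmod S(\g)\fn,\qquad z^q\equiv z(\,\cdot+\rho_0)\bmod U(\g)\fn,
\end{equation}
where $2\rho_0$ is a character of $T$. Every $f\in\g^*$ with $f(Z)\neq0$ is conjugate to a point of $\fn^\perp$: first kill $f|_V$, then use $L$. The same argument shows that the common level sets of $Z\neq 0$ and the $z^c$ consist of finitely many orbits.

For almost all reductions we have
\begin{equation}\label{eq:veld}
\phi(z^c)=(\wp z)^q .
\end{equation}
Indeed, $\phi(h)=h^p-h$ for a cocharacter $h$, and $\wp z$ is unchanged by the shift $\rho_0$. By \eqref{eq:hc}, the difference of the two sides is a $G$-invariant element of $U(\g)[Z^{-1}]\fn$. Its symbol is an invariant vanishing on $\fn^\perp$, so it is zero.

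\point\label{p:classical} (The classical algebra) Shrink $X$ so that it is smooth, $\dim\g_x$ is constant and $Z\notin\g_x$. Put
\[
M=\{(x,f)\in X\times\g^*\mid f|_{\g_x}=0,\ f(Z)=1\}.
\]
An element of $\fz$ is constant along the conormal directions to the orbits. So it is an invariant regular function on $M$, after shrinking $X$ further. By the finiteness of orbits just noted, it is algebraic over the $z^c$.

{\bf Lemma.} {\it There are a rational subspace $\fa^*\subset\ft^*$ and a generic point $\xi$ of $\fa^*$, with coordinates algebraic over $k(M)$, such that $z^c=z(\xi)$ on $M$. If $W_M$ is the Galois group of $k(M)(\xi)$ over $k(M)$, then $\fz=k[\fa^*]^{W_M}$, and condition \ref{p:datum}(i) holds.}

{\it Proof.} The image of $\fb_x$ in $\fb/\fn=\ft\oplus kZ$ is algebraic. So it is $\mathfrak s$ or $\mathfrak s\oplus kZ$, where $\mathfrak s$ is the Lie algebra of a subtorus. By Rosenlicht's theorem and noetherian induction, $X$ is a finite disjoint union of smooth irreducible $B$-stable pieces $Y$ with the following properties. On $Y$ the dimension of $\fb_x$ and this image are constant, and $\mathfrak s^\perp\subset\ft^*$ is spanned by the weights of invertible $B$-eigenfunctions on $Y$.

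Let $(x,f)$ be the generic point of $M$. Choose a point $g$ of $G$, with coordinates algebraic over $k(\mu)$, such that $g^{-1}f\in\fn^\perp$. Let $Y$ be the piece containing $g^{-1}x$. Put $\fa^*=\mathfrak s^\perp$ and $\xi=(g^{-1}f)|_\ft$. Then $z^c=z(\xi)$ by \eqref{eq:hc}. The variety
\[
M_Y=\{(x',f')\in M\mid x'\in Y,\ f'|_\fn=0\}
\]
is nonempty, so the image of $\fb_{x'}$ is $\mathfrak s$. Therefore $(x',f')\mapsto(x',f'|_\ft)$ makes $M_Y$ an affine bundle over $Y\times\fa^*$. In particular the image of $M$ in $\ft^*/W$ contains that of $\fa^*$, so $\xi$ is generic in $\fa^*$. The group $W_M$ acts on $\fa^*$ through elements of $W$.

An element $a\in\fz$ restricts to a regular function on $M_Y$ which is algebraic over $k(\fa^*)$. Such a function is a polynomial on $\fa^*$. By invariance $a=a(\xi)$, so $a\in k[\fa^*]^{W_M}$. Conversely, an element of $k[\fa^*]^{W_M}$ is a rational function on $M$ which is integral over the $z^c$. It is therefore regular and invariant.

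Finally, let $\Delta$ be an invertible $B$-eigenfunction on $Y$, with $h\Delta=\omega(h)\Delta$ for $h\in\ft$. Put $u=\Delta(g^{-1}x)$. It is killed by $Z$, so it is algebraic over $\Frac\cO$. The Hamiltonian field of $z^c$ kills $k(\mu)$, hence the coordinates of $g$. It moves $g^{-1}x$ by the element $dz^c(g^{-1}f)$ of $\g$. By \eqref{eq:hc} this element lies in $\fb$ and has $\ft$-component $dz(\xi)$. So $\{z^c,u\}=(\partial_\omega z)(\xi)\,u$. Both sides are derivations in $z^c$, so the identity extends to the algebraic extension $\fz$. Q.E.D.

The field $\Frac\fz$ is algebraically closed in $\Frac\cO$, since an element integral over $\fz$ lies in $\cO$ and is invariant. The point $\xi$ is determined up to $W$ by the equations $z^c=z(\xi)$, so the choices made above are immaterial.

\point\label{p:unique} (The quantum algebra) Now let $Z$ be a variable again, and form $\oM$, $A$ and $\cA$ as in \ref{p:model}. Extend $\xi$ to $\oM$ as a homogeneous function of degree one. If $a\in k[\fa^*]^{W_M}$ is homogeneous of degree $d$, then $Z^da(\xi)$ is integral over $S(\g)$, so it lies in $A$.

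{\bf Proposition.} {\it There is a unique homomorphism $Q:k[\fa^*]^{W_M}\to\cA[Z^{-1}]$, with image commuting with $\hat\mu(\g)$, such that:

(1) $\sigma(Q(a))=a(\xi)$ for homogeneous $a$;

(2) for some $\rho\in\ft^*$ orthogonal to $\fa^*$ and all $z\in S(\ft)^W$, the polynomial $z(\,\cdot+\rho)$ on $\fa^*$ is $W_M$-invariant and is sent to $\hat\mu(z^q)$.

\noindent For almost all reductions it satisfies $Q(\wp a)=\phi(a(\xi))$.}

{\it Proof of uniqueness.} Let $(Q,\rho)$ and $(Q',\rho')$ be two solutions. By (2) their images are integral over the $\hat\mu(z^q)$, so they commute by \ref{p:central}. Take an algebraic closure of the field which they generate, and extend the degree absolute value to it. Write $Q(a)=a(\zeta)$ and $Q'(a)=a(\zeta')$. By (1), the leading terms of $\zeta$ and $\zeta'$ are $W_M$-conjugate generic points of $\fa^*$. By (2), $\zeta+\rho=w(\zeta'+\rho')$ for some $w\in W$. Since $\zeta$ and $\zeta'$ are generic and $w$ is an isometry, $w\fa^*=\fa^*$, $w\rho'=\rho$ and $\zeta=w\zeta'$. Comparing leading terms, we see that $w$ acts on $\fa^*$ as an element of $W_M$. Hence $Q=Q'$.

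\point\label{p:charp} (Existence in large characteristic) Pass to a reduction. For almost all of them $q$ is nondegenerate on $\fa^*$, the group $W_M$ is still the Galois group in \ref{p:classical}, and \ref{p:normal} and \eqref{eq:veld} hold. Let $\cC\subset\cA[Z^{-1}]$ be generated by $Z^{\pm1}$, the $\hat\mu(z^q)$, and the $\phi(a(\xi))$ for $a\in k[\fa^*]^{W_M}$. It is central by \ref{p:normal}(a). Extend the degree absolute value to an algebraic closure $\Omega$ of $\Frac\cC$. Choose points $\xi'\in\fa^*(\Omega)$ and $\vartheta\in\ft^*(\Omega)$ with
\[
a(\xi')^p=\phi(a(\xi)),\qquad z(\vartheta)=\hat\mu(z^q).
\]
By \eqref{eq:veld} we may replace $\vartheta$ by a $W$-conjugate so that $\vartheta^p-\vartheta=\xi'^p$, coordinatewise. Decompose $\vartheta=\zeta+\rho$, with $\zeta\in\fa^*(\Omega)$ and $\rho\perp\fa^*$. The decomposition is defined over $\mathbb F_p$, so
\[
\rho\in\ft^*(\mathbb F_p),\qquad \zeta^p-\zeta=\xi'^p .
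\]
The point $\xi'$ has degree one, and its leading term is a $W_M$-conjugate of $\xi$. The last equation shows that $\zeta$ has the same leading term. In particular, $Z$ and the coordinates of $\zeta$ are algebraically independent.

Thus $\Frac\cC$ is the subfield of $k(Z,\zeta)$ generated by $Z$, the $z(\zeta+\rho)$ and the $(\wp a)(\zeta)$. For $p>|W|$, the field $k(\zeta)$ is Galois over the field generated by the $z(\zeta+\rho)$. Its Galois group acts linearly on $\fa^*$, through the elements of $W$ preserving $\fa^*$ and $\rho$. So $\Frac\cC=k(Z,\zeta)^{W'}$ for some finite linear group $W'$. As $W'$ fixes all the $\wp a$, we have $W'\subset W_M$. Conversely, let $b$ be a homogeneous $W'$-invariant polynomial. Then $b(\zeta)$ is a fraction of differential operators, so its symbol is a rational function on $\oM$. Hence $b$ is $W_M$-invariant. We conclude that $W'=W_M$.

Put $Q(a)=a(\zeta)\in\Frac\cC$. Then (1), (2) and $Q(\wp a)=\phi(a(\xi))$ hold. Let $a$ be homogeneous of degree $d$, and extend it to $\ft^*$ by orthogonal projection. Then $Q(a)$ is a root of the polynomial $\prod_{w\in W}(t-a(w\vartheta))$ in $t$. Its coefficients are elements $\hat\mu(z^q)$ with $z$ homogeneous of degrees $d,2d,\dots$. So $Z^dQ(a)$ is integral over the centre of $\cA$. By \ref{p:normal}(b), it is an element of $\cA$, of order at most $2d$.

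\point\label{p:transfer} (Return to characteristic zero) Choose homogeneous generators $a_i$ of $k[\fa^*]^{W_M}$, of degrees $d_i$. Regard $\rho$ and the elements $v_i=Z^{d_i}Q(a_i)$ of $\cA_{\le2d_i}$ as unknowns. These spaces are finite-dimensional and commute with almost all reductions. The requirements of \ref{p:unique} are finitely many polynomial equations: the commutation relations, the relations among the $a_i$, the values of the symbols, and (2) for generators of $S(\ft)^W$.

By \ref{p:charp}, the equations are solvable in almost all reductions. Hence they are solvable over $k$. By uniqueness, the set of possible tuples $(v_i)$ is a single point. By constructibility, the same is then true in almost all reductions. So the map built in \ref{p:charp} is the reduction of $Q$. This proves Proposition~\ref{p:unique}. Q.E.D.

Setting $Z=1$ gives a Harish-Chandra datum with $Q(\fz)\subset\cD$. By (2), the image is integral over $\hat\mu(U(\g))$. Uniqueness gives naturality, and also Galois descent when $k$ is not algebraically closed. Theorem~\ref{p:birational} therefore holds for the groups of this section.

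\section{Fourier transform and end of the proof}\label{s:end}

\point (An abelian ideal) We prove Theorem~\ref{p:birational} by induction on $\dim G$, over all ground fields at once. Let $\mathfrak u$ be the Lie algebra of the unipotent radical, $\mathfrak u_2$ its second centre, and $\fii$ the centre of $\mathfrak u_2$. This is a characteristic abelian ideal containing the centre of $\mathfrak u$, and hence $Z$.

Suppose that $\fii=kZ$. Then $\mathfrak u_2$ is a Heisenberg algebra. Each element of $\mathfrak u$ acts on it as some element of $\mathfrak u_2$ does, so $\mathfrak u$ is the sum of $\mathfrak u_2$ and its centralizer $\mathfrak c$. The ideal $\mathfrak c/kZ$ of the nilpotent algebra $\mathfrak u/kZ$ meets the centre $\mathfrak u_2/kZ$ trivially, so it is zero. Thus $\mathfrak u=\mathfrak u_2$, and Section~\ref{s:heis} applies. From now on $\dim\fii>1$.

\point\label{p:fourier} (Fourier transform) Let $K_0=k(X)^\fii$. A generic orbit of the vector group $\exp\fii$ is an affine space. Therefore
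\[
k(X)=K_0(x_1,\dots,x_m,s),\qquad Z=\partial/\partial s,
\]
where $\fii$ acts by $K_0$-linear combinations of the $\partial/\partial x_j$ and $\partial/\partial s$, and spans them over $K_0$. The space of affine functions
\[
\mathrm{Aff}=\{h\in k(X)\mid\fii h\subset K_0\}=K_0\langle1,x_1,\dots,x_m,s\rangle
\]
is $G$-stable. Let $\hat X$ parametrize the affine functions $h=\hat s+\sum y_jx_j+s$ on the generic orbits, that is, those with $Zh=1$. Its function field is $K_0(y,\hat s)$. The group $G$ acts on it birationally, with $Z=-\partial/\partial\hat s$. By Weil's regularization theorem we obtain a system. Denote its algebras by $\hat\cD$ and $\hat\cO$.

The substitution
\[
\partial/\partial x_j\mapsto y_j,\qquad x_j\mapsto-\partial/\partial y_j,
\]
which is the identity on $\cD(K_0)$, identifies the subalgebra $\cD(K_0)[x,\partial/\partial x]$ of $\cD$ with the subalgebra $\cD(K_0)[y,\partial/\partial y]$ of $\hat\cD$. Hence $\Frac\cD=\Frac\hat\cD$. In the same way $\Frac\cO=\Frac\hat\cO$ as Poisson fields.

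Consider the vector fields on $X$ which commute with $Z$ and preserve $K_0$ and $\mathrm{Aff}$. They include $\g$, and they act on $\hat X$. The substitution carries the Lie derivative along such a field to the Lie derivative along the induced field on $\hat X$. The only case needing a check is
\[
x_i\frac{\partial}{\partial x_j}+\tfrac12\delta_{ij}\ \longmapsto\ -\Big(y_j\frac{\partial}{\partial y_i}+\tfrac12\delta_{ij}\Big),
\]
and it is here that half-densities are needed. These Lie derivatives generate the subalgebra. So the identification is independent of the coordinates, and it respects $\hat\mu$. Likewise the identification of Poisson fields respects $\mu$. After reduction the two commute with $\phi$, as one sees on the generators.

Let $a\in\fz$. Write $y_j$ for the symbol of $\partial/\partial x_j$, and $\eta_l$ for the symbols of coordinate fields of $K_0$. The equations $\{\fii,a\}=0$ express each $\partial a/\partial x_j$ as a $K_0[y]$-linear combination of the $\partial a/\partial\eta_l$. Descending induction on the degree in $\eta$ gives
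\begin{equation}\label{eq:poly}
a\in K_0[x,y,\eta].
\end{equation}
Thus $a$ is a regular symbol on $\Spec K_0[y]$.

\point\label{p:stab} (Passing to a stabilizer) In $\hat\cD$, an element $e\in\fii$ acts as a function $\nu(e)\in K_0[y]$, with $\nu(Z)=1$. Let $F_0$ be the field generated by these functions, and $F_1$ its algebraic closure in $K_0(y)$. Regard $\nu$ as a point of $\fii^*$ over $F_1$. Let $G^\nu$ be the identity component of its stabilizer, and let $X'$ be $\hat X$ viewed as a variety over $F_1$. The group
\[
G'=G^\nu/\exp(\ker\nu)
\]
acts on $X'$, and $\dim G'<\dim G$. The representation defining $q$ may be taken semisimple; it is then trivial on $\exp\fii$, so $q$ descends to $G'$. We obtain a system over $F_1$. By \ref{p:half}, its algebras $\cD'$ and $\cO'$ are the centralizers of $F_1$ in $\hat\cD$ and $\hat\cO$.

We claim that $\fz\subset\fz'$. An element $a\in\fz$ commutes with $F_0$, hence with $F_1$. So it lies in $\cO'$, and it is $G'$-invariant. Choose $\gamma_1,\dots,\gamma_r\in\g$ forming a basis of $(\g\otimes F_1)/\g^\nu$. They induce linearly independent derivations of $F_1$. Hence the $\mu(\gamma_i)$ are algebraically independent over $\Frac\cO'$. Now $a$ is algebraic over the field generated by $F_1$, $\mu(\g^\nu)$ and the $\mu(\gamma_i)$. It is therefore algebraic over the field generated by $F_1$ and $\mu(\g^\nu)$, which proves the claim.

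\point (End of the proof of Theorem~\ref{p:birational}) By induction the system $(G',X')$ has a natural datum $(\cP,Q)$ with $\fz'\subset\cP$. The inclusions
\[
\Frac\cO'\subset\Frac\hat\cO=\Frac\cO,\qquad \Frac\cD'\subset\Frac\hat\cD=\Frac\cD
\]
are canonical and compatible with the brackets and with $\phi$. The first is a purely transcendental extension. So $(\cP,Q)$ is a natural datum for $(G,X)$ and for $(G,\hat X)$, and $\fz\subset\cP$.

Let $a\in\fz$. By induction $Q(a)\in\cD'\subset\hat\cD$, and by naturality it is $G$-invariant. By \eqref{eq:poly} we may apply \ref{p:regular} to the system $(G,\hat X)$, at every prime divisor of $\Spec K_0[y]$. It gives
\[
Q(a)\in\cD(K_0)[y,\partial/\partial y]\subset\cD .
\]

It remains to check algebraicity. The algebra $\g^\nu$ has a basis of elements $\sum f_j\gamma_j$ with $f_j\in F_0$ and $\gamma_j\in\g$. By \eqref{eq:lie}, such an element acts on $X'$ by
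\[
\tfrac12\sum\big(f_j\hat\mu(\gamma_j)+\hat\mu(\gamma_j)f_j\big).
\]
This operator, like $F_0$, lies in the skew field generated by $\hat\mu(\g)$. By induction $Q(a)$ is algebraic over the skew field generated by these operators and $F_1$. Since $F_1$ is finite over $F_0$, it is algebraic over $\hat\mu(U(\g))$. This proves Theorem~\ref{p:birational}, and with it the main theorem. Q.E.D.

\point (Proof of the corollaries) At a point $m\in T^*X$, the kernel of the differential of the moment map is the symplectic orthogonal of $\g m$. So an invariant $a$ lies in $\fz(X)$ if and only if its Hamiltonian field is generically tangent to the orbits.

If the generic orbits are coisotropic, this holds for every invariant. Then $\gr\fZ(X)=\cO(T^*X)^G$, which contains $\gr\cD(X)^G$. Hence $\fZ(X)=\cD(X)^G$, and Corollary~A follows.

In Corollary~B, the differentials of the symbols of invariant operators generically span the annihilator of $\g m$. So an invariant which Poisson commutes with these symbols lies in $\fz(X)$. Conversely, $\fz(X)$ commutes with all invariants. Thus the Poisson centre is $\fz(X)$, and it contains the symbol of every central operator. By induction on the order, the centre of $\cD(X)^G$ is $\fZ(X)$. Q.E.D.

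\section{Conclusion and perspectives}

For every algebraic action, the part of the commutant which is algebraic over $U(\g)$ has been identified with its classical limit. For multiplicity free actions this is the whole commutant.

Several questions are not settled here. We make no claim about the full centres when the hypothesis of Corollary~B fails, since they may then contain elements which are not algebraic over $\g$. The proof uses algebraic groups in an essential way, through the rationality of $\fa^*$ and the $p$-th power map. It does not cover non-algebraic Lie algebras of vector fields. We have also not examined whether $Q$ depends on the auxiliary form $q$.

Finally, $Q$ is obtained by induction and not by a closed formula. On the group, both the realization of \cite{DMSS} and Duflo's map are given by series with Bernoulli coefficients. It would be interesting to know what replaces these series for a general action, where even the existence of $Q(a)$ is not visible from a choice of ordering.

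\begin{thebibliography}{Torossian}

\bibitem[BKK]{BKK} {\sc A.~Belov-Kanel, M.~Kontsevich}, {\em Automorphisms of the Weyl algebra}, Lett. Math. Phys. 74 (2005), 181--199.

\bibitem[BMR]{BMR} {\sc R.~Bezrukavnikov, I.~Mirkovi\'c, D.~Rumynin}, {\em Localization of modules for a semisimple Lie algebra in prime characteristic}, Ann. of Math. 167 (2008), 945--991.

\bibitem[CatTor]{CT} {\sc A.~S.~Cattaneo, C.~Torossian}, {\em Quantification pour les paires sym\'etriques et diagrammes de Kontsevich}, Ann. Sci. \'Ec. Norm. Sup. 41 (2008); {\tt math/0609693}.

\bibitem[CorGr]{CG} {\sc L.~Corwin, F.~Greenleaf}, {\em Commutativity of invariant differential operators on nilpotent homogeneous spaces with finite multiplicity}, Comm. Pure Appl. Math. 45 (1992), 681--748.

\bibitem[DMS\v S]{DMSS} {\sc N.~Durov, S.~Meljanac, A.~Samsarov, Z.~\v Skoda}, {\em A universal formula for representing Lie algebra generators as formal power series with coefficients in the Weyl algebra}, J. Algebra 309 (2007), 318--359; {\tt math/0604096}.

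\bibitem[Duflo1]{Duflo1} {\sc M.~Duflo}, {\em Op\'erateurs diff\'erentiels bi-invariants sur un groupe de Lie}, Ann. Sci. \'Ec. Norm. Sup. 10 (1977), 265--288.

\bibitem[Duflo2]{Duflo2} {\sc M.~Duflo}, in {\em Open problems in representation theory of Lie groups} (T.~Oshima, ed.), Conference on analysis on homogeneous spaces, Katata, 1986.

\bibitem[FLMM]{FLMM} {\sc H.~Fujiwara, G.~Lion, B.~Magneron, S.~Mehdi}, {\em A commutativity criterion for certain algebras of invariant differential operators on nilpotent homogeneous spaces}, Math. Ann. 327 (2003), 513--544.

\bibitem[Knop1]{Knop1} {\sc F.~Knop}, {\em Weylgruppe und Momentabbildung}, Invent. Math. 99 (1990), 1--23.

\bibitem[Knop2]{Knop2} {\sc F.~Knop}, {\em A Harish-Chandra homomorphism for reductive group actions}, Ann. of Math. 140 (1994), 253--288.

\bibitem[Losev]{Losev} {\sc I.~Losev}, {\em Lifting central invariants of quantized Hamiltonian actions}, Mosc. Math. J. 9 (2009), 359--369.

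\bibitem[MirRum]{MR} {\sc I.~Mirkovi\'c, D.~Rumynin}, {\em Centers of reduced enveloping algebras}, Math. Z. 231 (1999), 123--132.

\bibitem[Raynaud]{Raynaud} {\sc M.~Raynaud}, {\em Sp\'ecialisation du foncteur de Picard}, Publ. Math. IH\'ES 38 (1970), 27--76.

\bibitem[Rybnikov]{Rybnikov} {\sc L.~Rybnikov}, {\em Structure of the center of the algebra of invariant differential operators on certain Riemannian homogeneous spaces}, Transform. Groups 9 (2004), 381--397.

\bibitem[Torossian]{Torossian} {\sc C.~Torossian}, {\em Op\'erateurs diff\'erentiels invariants sur les espaces sym\'etriques I, II}, J. Funct. Anal. 117 (1993), 118--214.

\bibitem[Veldkamp]{Veldkamp} {\sc F.~D.~Veldkamp}, {\em The center of the universal enveloping algebra of a Lie algebra in characteristic $p$}, Ann. Sci. \'Ec. Norm. Sup. 5 (1972), 217--240.

\end{thebibliography}
\end{document}
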